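# Slow motion of contact lines in fluids: the Cox–Voinov law for 3D Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous incompressible fluid in a three-dimensional open vessel, with gravity, surface tension, Navier slip, and a dynamic contact angle. The Cox–Voinov law predicts that for a small slip length $\varepsilon$ the contact line moves on the time scale $\log(1/\varepsilon)$, at a speed given by an explicit function of the apparent contact angle. We derive this law from the Navier–Stokes equations, for every Young angle in $(0,\pi)$ and for data of any size. Our main result is an a priori estimate valid for every solution whose free surface has bounded slope. It bounds the error in the law by the small-scale wrinkling of the contact line. The wrinkling vanishes in planar and axisymmetric flows, and is negligible when the contact line is uniformly $C^{1,\alpha}$. We also prove that it cannot develop when the macroscopic motion is slow. In each case the solutions converge to a nonlocal flow of capillary surfaces. The slope bound is assumed, not proved.

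## 1. Introduction

### 1.1. Equations of motion

We consider an open vessel whose upper part is a vertical channel with cross-section $D$. Here $D$ is either a smooth bounded domain in $\mathbb R^2$ or the periodic strip $(-\ell,\ell)\times\mathbb T$. Planar flows in the strip give the two-dimensional problem of Guo–Tice [12].

The fluid fills a bounded Lipschitz bottom $\mathcal V_{\rm btm}\subset\{z\le0\}$ and part of the channel:
$$\Omega(t)=\mathcal V_{\rm btm}\cup\{(x,z)\mid x\in D,\ 0<z<\zeta(x,t)\}.$$
We write $\Sigma(t)$ for the graph of $\zeta$ and $\Sigma_s(t)$ for the wetted solid boundary, with outward normal $\nu$. The contact line is the graph of $H=\zeta|_{\partial D}$. Set
$$\mathcal N=(-\nabla\zeta,1),\qquad Q(p)=\frac p{\sqrt{1+|p|^2}},\qquad \mathbb Du=\nabla u+\nabla u^T,\qquad S=PI-\mathbb Du .$$
In units where the density, viscosity, and surface tension equal one, the equations are
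$$\begin{cases}\partial_tu+u\cdot\nabla u+\operatorname{div}S=0,\quad \operatorname{div}u=0&\text{in }\Omega(t),\\ S\mathcal N=(g\zeta-\operatorname{div}Q(\nabla\zeta))\mathcal N,\quad\partial_t\zeta=u\cdot\mathcal N&\text{on }\Sigma(t),\\ u\cdot\nu=0,\quad (S\nu-\varepsilon^{-1}u)_{\rm tan}=0&\text{on }\Sigma_s(t),\\ \mathscr W(\partial_tH)=\cos\theta_e-Q(\nabla\zeta)\cdot\nu&\text{on }\partial D.\end{cases}\tag{1.1}$$
Here $g>0$ is gravity, $\varepsilon>0$ is the slip length, and $\theta_e\in(0,\pi)$ is the Young angle, measured through the fluid. The response function $\mathscr W$ is an increasing $C^2$ diffeomorphism of $\mathbb R$ with $\mathscr W(0)=0$.

### 1.2. Capillary surfaces and the Cox–Voinov flow

Let $r=\operatorname{dist}(x,\partial D)$, and let $s$ be arclength on $\partial D$. A plane of slope $p=(p^r,p^s)$ meets the wall at an angle $\theta(p)$, along a line with length element $m(p)\,ds$, where
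$$\cos\theta(p)=-Q^r(p),\qquad m(p)=\sqrt{1+(p^s)^2}.$$
Define
$$G(\theta)=\int_0^\theta\frac{\vartheta-\sin\vartheta\cos\vartheta}{2\sin\vartheta}\,d\vartheta,\qquad \mathcal G(p)=m(p)\big[G(\theta(p))-G(\theta_e)\big],$$
and introduce the slow time $\tau=t/N$, where $N=\log(1/\varepsilon)$.

A *capillary surface* is a Lipschitz weak solution of $g\zeta-\operatorname{div}Q(\nabla\zeta)=\text{const}$. The *Cox–Voinov flow* is the problem
$$\begin{cases}\zeta^*(\tau)\text{ is a capillary surface of fixed volume},\\ \partial_\tau\zeta^*=\mathcal G(\nabla\zeta^*)\quad\text{on }\partial D.\end{cases}\tag{1.2}$$
In the original time, the second line says that the contact line has normal speed $(G(\theta)-G(\theta_e))/\log(1/\varepsilon)$.

### 1.3. Previous work and origins of the law (1.2)

Huh–Scriven [15] observed that without slip a moving contact line dissipates energy at a logarithmically divergent rate. Voinov [20], Hocking–Rivers [14], and Cox [1] used formal asymptotics to convert this divergence into (1.2). The law is now the standard macroscopic description of wetting, and it motivates quasi-static droplet models such as that of Feldman–Kim [3].

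The published rigorous versions of the law that we know concern the thin-film equation. Giacomelli–Otto [7] proved the logarithmically corrected spreading rate. Giacomelli–Gnann–Otto [6] and Gnann–Wisse [9] treated traveling waves, and Delgadino–Mellet [2] studied the quasi-static limit.

The boundary conditions in (1.1) are those of Ren–E [19]. Guo–Tice [11, 12] proved a priori stability estimates in two dimensions, and Guo–Tice–Wu–Yang–Zheng [13] constructed the global solutions. Guo–Tice–Yang [10] recently obtained a priori estimates in three dimensions. Gnann–Knüpfer–Lam–Masmoudi–Sauer [8] treated Stokes flow with a small fixed angle. These results hold for fixed slip length and small data, so they do not reach the regime in which (1.2) appears.

### 1.4. Problem reformulation

We call a vector field *admissible* if it is solenoidal, belongs to $H^1$, and is tangent to $\Sigma_s$. Set
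$$\mathsf B(u,w)=\frac12\int_\Omega\mathbb Du:\mathbb Dw+\frac1\varepsilon\int_{\Sigma_s}u\cdot w,\qquad \mathscr I(\zeta)=\int_D\Big(\sqrt{1+|\nabla\zeta|^2}+\frac g2\zeta^2\Big)-\cos\theta_e\oint H,$$
where $\oint$ denotes integration over $\partial D$. The energy $\mathcal E=\frac12\|u\|_{L^2}^2+\mathscr I(\zeta)$ satisfies
$$\mathcal E(t)+\int_0^t\Big(\mathsf B(u,u)+\oint \partial_tH\,\mathscr W(\partial_tH)\Big)\le\mathcal E(0).\tag{1.3}$$
For admissible Lipschitz fields $\psi$ we have
$$\frac d{dt}\int_\Omega u\cdot\psi-\int_\Omega u\cdot(\partial_t\psi+u\cdot\nabla\psi)+\mathsf B(u,\psi)+\int_D(g\zeta-\operatorname{div}Q(\nabla\zeta))\,\psi\cdot\mathcal N=0.\tag{1.4}$$
The last integral is interpreted by integrating by parts and using the last line of (1.1).

A *solution* will mean a solution of (1.1) that is smooth away from the edges of $\Omega(t)$, has $\zeta\in C^1$ up to the boundary, and obeys (1.3) and (1.4).

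## 2. Main results and discussion

### 2.1. Dissipation, apparent slope, and other notation

Fix $M\geq1$ and $T>0$. We always consider solutions on $[0,NT]$ such that
$$M^{-1}\le\zeta\le M,\qquad|\nabla\zeta|\le M,\qquad\|u(0)\|_{L^2}\le M.\tag{2.1}$$
The notation $\lesssim$ hides constants that depend on $M$, $T$, the vessel, $g$, $\theta_e$, and $\mathscr W$. They never depend on $\varepsilon$ or on the scale $\delta$ introduced below.

*Dissipation.* We write
$$[\![F]\!]=\frac1N\int_0^{NT}F\,dt=\int_0^TF\,d\tau,\qquad \mathcal D=\mathsf B(u,u)+\oint\partial_tH\,\mathscr W(\partial_tH)+\frac1N.$$
By (1.3), $\|u\|_{L^2}\lesssim1$ and $[\![\mathcal D]\!]\lesssim1/N$.

*Apparent slope.* Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_\rho(r)=\chi(r/\rho)$. Let $J_\rho$ be convolution in $s$ with a standard even mollifier supported in $[-\rho,\rho]$. The apparent slope at scale $\rho$ is
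$$p_\rho(s,t)=\int\chi_\rho\,J_\rho(\partial_r\zeta,\partial_s\zeta)\,dr\Big/\int\chi_\rho\,dr .$$

*Wrinkling.* For small $\delta>0$ we set $\delta_1=\delta^{1/3}$, $\delta_2=\delta^{2/3}$, and
$$\omega=\sum_k\min(1,\delta_2|k|)\,|k|^2|\hat H(k)|^2 .$$
The sum runs over the Fourier modes on each component of $\partial D$. Thus $\omega$ measures the short-wave part of the slope of the contact line. We always have $\omega\lesssim1$.

### 2.2. Main results and discussion

Our first theorem is the law itself, for a single solution.

**Theorem 2.1.** *There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and $\varepsilon\le\delta^2$. Every solution obeying (2.1) satisfies*
$$\left|\Big[\oint\phi H\Big]_{\tau=0}^{\tau=T}-\int_0^T\!\!\oint\big(H\partial_\tau\phi+\phi\,\mathcal G(p_\delta)\big)\,d\tau\right|\lesssim\|\phi\|_{C^2}\Big(\delta^{1/3}+\frac{\log(1/\delta)}N+[\![\omega]\!]\Big)^{1/4}$$
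*for all $\phi\in C^2(\partial D\times[0,T])$.*

For planar and axisymmetric solutions $\omega=0$. The choice $\delta=N^{-3}$ then gives the error $(\log N/N)^{1/4}$.

The next two theorems identify the limit. In both, $(u^\varepsilon,\zeta^\varepsilon)$ is a family of solutions with $\varepsilon\to0$, of the same volume, obeying (2.1). We say that the family *converges to* $\zeta^*$ if, in slow time, $\zeta^\varepsilon\to\zeta^*$ in $L^2(0,T;H^1(D))$ and $H^\varepsilon\to\zeta^*|_{\partial D}$ uniformly.

**Theorem 2.2 (Arbitrary data).** *Suppose that $H^\varepsilon(0)\to H_0$ uniformly, and that $H^\varepsilon(t)$ is bounded in $C^{1,\alpha}(\partial D)$ uniformly in $t$ and $\varepsilon$, for some $\alpha\in(0,1)$. Then (1.2) has a unique solution $\zeta^*$ with the given volume and initial contact line $H_0$, in the class of functions bounded in some $C^{1,\alpha'}(\bar D)$ and continuous into $C^1(\bar D)$. The family converges to $\zeta^*$.*

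The $C^{1,\alpha}$ hypothesis is automatic for planar and axisymmetric flows. For slowly moving contact lines it can be dropped altogether.

**Theorem 2.3 (Slow contact lines).** *There is $a_0>0$, depending on $M$ but not on $T$, with the following property. Let $\zeta^*$ be a smooth solution of (1.2) on $[0,T]$ with $|\nabla\zeta^*|\le M$ and $|\theta(\nabla\zeta^*)-\theta_e|\le a_0$ on $\partial D$. If $\zeta^\varepsilon(0)\to\zeta^*(0)$ in $H^1$ and $\|u^\varepsilon(0)\|_{L^2}\to0$, then the family converges to $\zeta^*$.*

We note three consequences.

1. The limit depends neither on the response function $\mathscr W$ nor, in Theorem 2.2, on the initial velocity. The macroscopic law is produced by viscous stresses at the scales between $\varepsilon$ and $1$.
2. On shorter time scales the contact line is pinned. By (6.3) below, $\|H(t)-H(0)\|_{L^2}\lesssim(t/N)^{1/2}+1/N$.
3. If no capillary surface of the given volume spans the limiting initial contact line, then by Proposition 6.1 the bounds (2.1) must fail as $\varepsilon\to0$, for every $M$ and $T$. In the planar case this happens whenever $H_0$ differs from the mean height by more than $2\sqrt{2/g}$. Indeed, capillary surfaces have a first integral $\frac g2(\zeta-c)^2+(1+\zeta'^2)^{-1/2}$.

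These are a priori results. We do not prove that solutions exist up to time $NT$ or that they keep a bounded slope, and item 3 shows that this is not always so. On the other hand, we assume no bound on the curvature or the pressure, and none on the velocity beyond the energy inequality.

### 2.3. Technical overview and layout of paper

On the slow time scale the dissipation is of order $1/N$. In Sections 3 and 4 we deduce that the surface is nearly planar at every scale between $\varepsilon$ and $\delta$, with an error that is square summable over all these scales. The argument adapts Nirenberg's difference quotients. Inertia is absorbed because the test fields live near the wall, where the velocity is small.

In Section 5 we build a test field from the wedge flow of Moffatt [18] and Huh–Scriven [15], adapted at each point to the local slope of the unknown surface. With the right amplitude, the viscous term in (1.4) becomes a time derivative and the capillary term becomes $\partial_r\mathcal G$. This resembles the derivation of the vortex motion law for the Ginzburg–Landau equation by Jerrard–Soner [16], except that here the profile changes by order one across the scales.

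Section 6 proves Theorems 2.1 and 2.2. Section 7 proves Theorem 2.3 by a relative energy argument, in the spirit of Fischer–Hensel [4].

## 3. Basic tools

### 3.1. Collar coordinates and Hardy estimates

Near $\partial D$ we use the coordinates $(r,s)$, with area element $j\,dr\,ds$, where $j=1+O(r)$. There we write $\nabla=(\partial_r,\partial_s)$ and $dx=dr\,ds$. We identify a vector field with its components in the representation $w=j^{-1}(w^r\partial_r+w^s\partial_s+w^z\partial_z)$. Solenoidal fields then have zero flat divergence, and the flat flux of $u$ is $u\cdot\mathcal N=j\,\partial_t\zeta$.

The last term in (1.4) becomes $\mathcal F(\psi\cdot\mathcal N)$, where
$$\mathcal F(\eta)=\int\big(\tilde Q(x,\nabla\zeta)\cdot\nabla\eta+b\eta\big)\,dx-\oint\big(\cos\theta_e-\mathscr W(\partial_tH)\big)\eta .\tag{3.1}$$
Here $|b|\lesssim1$. The function $\tilde Q=Q(p)+O(r)$ is smooth and uniformly monotone in $p$ on bounded sets.

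Let $d=\zeta(x)-z$ denote the depth, and let $\|w\|_{\mathsf B}^2=\mathsf B(w,w)$. Unlabeled norms are $L^2$ norms.

**Lemma 3.1.** *With $d_0=1/(2M)$, we have*
$$\|w\|^2_{H^1(z>0)}+\int_{d<d_0}\frac{|w|^2}{(r+\varepsilon)^2}+\sup_{d<d_0}\int_D\frac{|w(x,\zeta-d)|^2}{r+\varepsilon}\,dx\lesssim\|w\|_{\mathsf B}^2,$$
$$\int_D\frac{|\partial_t\zeta|^2}{r+\varepsilon}+\oint\big(|\partial_tH|^2+\mathscr W(\partial_tH)^2\big)\lesssim\mathcal D .$$

*Proof.* The first term is bounded by Korn's inequality in uniformly Lipschitz domains. For the second, use the coordinates $(r,s,d)$ and the Hardy inequality
$$\int \frac{|f|^2}{(r+\varepsilon)^2}\,dr\lesssim\int|f'|^2\,dr+\frac{|f(0)|^2}\varepsilon .$$
For the third, apply the scaled trace inequality on each strip $r+\varepsilon\sim\rho$ and sum over dyadic $\rho$. This also bounds $\partial_t\zeta$. Finally, (1.1) gives $|\mathscr W(\partial_tH)|\le2$, and on this range $|\mathscr W(V)|$ is comparable to $|V|$. ∎

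For a large constant $C_1=C_1(M)$ and small $\lambda$, we set
$$E_\lambda(w)=\int_{d<C_1\lambda}|\nabla w|^2(d/\lambda)^{1/2}.$$
The sum of $E_\lambda(w)$ over any dyadic sequence of small scales is $\lesssim\|w\|_{\mathsf B}^2$.

### 3.2. Test fields

**Lemma 3.2.** *Let $\lambda$ and $R\ge\max(\lambda,\varepsilon)$ be small. Let $\eta=\operatorname{div}\Theta$, where $\Theta(x,t)$ is supported in $r\le R$ and $\Theta^r=0$ on $\partial D$. Suppose that $\Theta$ and $\eta$ vanish on $\partial D$, and that*
$$\lambda|\nabla\eta|+|\nabla\Theta|+\lambda^{-1}|\Theta|\le A .$$
*Put $\Gamma=\|\nabla\eta\|+\lambda^{-1}\|\nabla\Theta\|+\lambda^{-2}\|\Theta\|$ and $\Gamma'=\|\partial_t\eta\|+\lambda^{-1}\|\partial_t\Theta\|$. Then there is an admissible $\psi$ with $\psi\cdot\mathcal N=\eta$ such that*
$$|\mathsf B(w,\psi)|\lesssim\lambda^{1/2}\Gamma E_\lambda(w)^{1/2}\quad\text{for all }w,$$
$$\big|[\![\mathcal F(\eta)+\mathsf B(u,\psi)]\!]\big|\lesssim[\![AR\mathcal D+\lambda(R\mathcal D)^{1/2}\Gamma']\!]+A\lambda^{1/2}/N .$$
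*If $\lambda=\varepsilon$, the vanishing hypothesis can be dropped, with $\|w\|_{\mathsf B}^2$ in place of $E_\lambda(w)$.*

*Proof.* Let $\zeta_\lambda$ be a mollification of $\zeta$ at scale $\lambda$, one-sided in $r$. Let $\xi=\chi(3(\zeta_\lambda-z)/(C_1\lambda))$. This function equals one near $\Sigma$ and is supported in $d<C_1\lambda$. Take
$$\psi=(-\Theta\,\partial_z\xi,\ \eta\xi+\Theta\cdot\nabla_x\xi).$$
This field is admissible and has flux $\eta$. It vanishes on the wall when $\Theta$ and $\eta$ do.

Its gradient is bounded by a function of $x$ alone, whose norm is $\lesssim\Gamma$. The Cauchy–Schwarz inequality with the weight $(d/\lambda)^{1/2}$ gives the first estimate. When $\lambda=\varepsilon$, the trace inequality bounds the additional wall term by $\varepsilon^{1/2}\Gamma\|w\|_{\mathsf B}$.

Next, we have $|\psi|\lesssim A$, $|\nabla\psi|\lesssim A/\lambda$, and
$$|\partial_t\psi|\lesssim|\partial_t\eta|+\lambda^{-1}|\partial_t\Theta|+A\lambda^{-1}V,$$
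where $V$ is a local average of $|\partial_t\zeta|$. By Lemma 3.1, the $L^2(r<R)$ norms of $V$ and of $u$ at any fixed depth are $\lesssim(R\mathcal D)^{1/2}$. This bounds the second term in (1.4). The first term contributes only its endpoint values, which are $\lesssim A\lambda^{1/2}$. ∎

**Lemma 3.3.** *Let $\varepsilon\le\rho\le2\delta_1$. Let $\eta$ be supported in $r\le2\rho$, with $|\eta|+\rho|\nabla\eta|\le A$ and $\|\partial_t\eta\|^2\lesssim\mathcal D/\rho$. Suppose that $\eta=0$ on $\partial D$. Then there is an admissible $\psi$, with $\psi\cdot\mathcal N=\eta$ for $r<\delta_1/2$, such that*
$$|\mathsf B(w,\psi)|\lesssim\rho^{1/2}\|\nabla\eta\|\sum_{2^i\rho\le4\delta_1}2^{-i}E_{2^i\rho}(w)^{1/2},$$
$$\big|[\![\mathcal F(\eta)+\mathsf B(u,\psi)]\!]\big|\lesssim\frac{\delta_1+A\rho^{1/2}}N+\frac{A\rho}{\delta_1}.$$
*If $\rho=\varepsilon$, the vanishing hypothesis can be dropped, with $\|w\|_{\mathsf B}$ in place of the sum.*

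*Proof.* Let $\bar\eta=\int\eta\,dr$. Let $a_\lambda(r)$ be a rescaled bump of mass one supported in $(\lambda/2,\lambda)$, and put $n_\lambda=a_\lambda J_\lambda\bar\eta$. Let $\lambda_*$ be the first number $2^i\rho$, $i\geq0$, that is at least $\delta_1$. Write
$$\eta=(\eta-n_\rho)+\sum_{\lambda=2^i\rho<\lambda_*}(n_\lambda-n_{2\lambda})+n_{\lambda_*}.$$
Each bracket is the sum of a function with zero integral in $r$ and a term $a_{\lambda'}(J_\lambda-J_{2\lambda})\bar\eta$ or $a_\rho(1-J_\rho)\bar\eta$. Taking a primitive in $r$ of the former and in $s$ of the latter writes the bracket as $\operatorname{div}\Theta$.

Lemma 3.2 applies to the bracket at scale $\lambda$, with $R\sim\lambda$ and amplitude $\lesssim A\rho/\lambda$. Since $\|\bar\eta\|\lesssim\rho^{3/2}\|\nabla\eta\|$ and $\|\partial_t\bar\eta\|\lesssim\mathcal D^{1/2}$, we have
$$\lambda^{1/2}\Gamma\lesssim(\rho/\lambda)\rho^{1/2}\|\nabla\eta\|,\qquad\Gamma'\lesssim(\mathcal D/\lambda)^{1/2}.$$
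Now sum over $\lambda$, and note that (3.1) gives $|\mathcal F(n_{\lambda_*})|\lesssim A\rho/\delta_1$. ∎

## 4. Oscillation of the slope

### 4.1. Along the contact line

Let $D_hf=f(s+h)-f(s)$ and $\tilde H(r,\cdot)=J_rH$. Set
$$X_h=\|\chi_{\delta_1}\nabla D_h\zeta\|,\qquad Y_h=\|\nabla D_h\tilde H\|,\qquad\mathcal T=\int_0^{\delta_2}\frac{X_h^2\,dh}{(h+\varepsilon)^2}.$$
By Plancherel's theorem, $Y_h^2\lesssim\sum_k\min(1,k^2h^2)|k||\hat H|^2$. Hence
$$\int_0^{\delta_2}Y_h^2\,h^{-2}dh\lesssim\omega.\tag{4.1}$$

**Proposition 4.1.** *We have $[\![\mathcal T]\!]\lesssim[\![\omega]\!]+\delta_1+1/N$.*

*Proof.* For $0<h<\delta_2$, let
$$f=\chi_{\delta_1}^2(\zeta-\tilde H),\qquad F=D_hf,\qquad\eta_h=h^{-1}D_{-h}F .$$
The function $f$ is uniformly Lipschitz and vanishes on $\partial D$. Also $\|\partial_tf\|^2\lesssim\delta_1\mathcal D$ and $\|\nabla F\|\lesssim X_h+Y_h+h\delta_1^{-1/2}$.

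*Step 1: Lower bound.* By (3.1),
$$h\mathcal F(\eta_h)=\int D_h\tilde Q\cdot\nabla F+\int bD_{-h}F .$$
Monotonicity gives $D_h\tilde Q\cdot\nabla D_h\zeta\ge c|\nabla D_h\zeta|^2-Ch^2$. Also $|D_h\tilde Q|\lesssim|\nabla D_h\zeta|+h$ and $\|D_{-h}F\|\le h\|\nabla F\|$. Therefore
$$h\mathcal F(\eta_h)\ge cX_h^2-C(Y_h^2+h^2/\delta_1).\tag{4.2}$$

*Step 2: Upper bound.* We have $\eta_h=\operatorname{div}\Theta$, with $\Theta^r=0$ and $\Theta^s=-h^{-1}\int_{-h}^0F(r,s+s')\,ds'$. Split $\Theta$ into:

- the piece $(1-J_{2h})\Theta$, at scale $\lambda=h$;
- the pieces $(J_\lambda-J_{2\lambda})\Theta$, for $\lambda=2h,4h,\dots$;
- a last piece $J_\lambda\Theta$, at a fixed small scale.

Because $F=D_hf$, each piece satisfies the hypotheses of Lemma 3.2 with $R=\max(2\delta_1,\lambda)$ and
$$A\lesssim h/\lambda,\qquad\Gamma\lesssim\lambda^{-1}\|\nabla F\|,\qquad\Gamma'\lesssim h\lambda^{-2}(\delta_1\mathcal D)^{1/2}.$$
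For the last piece we also used Poincaré's inequality for $F$. Summing over $\lambda$ gives
$$\big|[\![\mathcal F(\eta_h)]\!]\big|\lesssim[\![h^{-1/2}\|\nabla F\|\,e_h]\!]+\frac{\delta_1+h^{1/2}}N,\tag{4.3}$$
where $e_h=\sum_i2^{-i/2}E_{2^ih}(u)^{1/2}$ satisfies $\int e_h^2\,dh/h\lesssim\mathcal D$.

*Step 3: Conclusion.* Combine (4.2) and (4.3), absorb $X_h$, and integrate against $h\,dh/(h+\varepsilon)^2$. This measure is at most $dh/h$ and has total mass $\lesssim N$. The result follows from (4.1) and $\delta_2/\delta_1=\delta_1$. ∎

### 4.2. Across the contact line

For dyadic $\rho=2^i\varepsilon\le16\delta$, define
$$\beta_\rho^2=\frac1\rho\int\chi_\rho|\nabla\zeta-p_\rho|^2dx,\qquad\gamma_\rho^2=\frac1{\rho^2}\int_0^\rho X_h^2\,dh,\qquad o_\rho=\beta_\rho+\gamma_\rho,\qquad\mathcal O=\sum_\rho o_\rho^2 .$$
Then $\sum_\rho\gamma_\rho^2\lesssim\mathcal T$. Writing $\zeta^\parallel=J_\rho\zeta$, on $r<2\rho$ we have
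$$\|\nabla\zeta-\nabla\zeta^\parallel\|+\rho\|\partial_s\nabla\zeta^\parallel\|\lesssim\rho^{1/2}\gamma_\rho .\tag{4.4}$$
It follows that, in $L^2(\partial D)$,
$$\rho\|\partial_sp_\rho\|\lesssim\gamma_\rho,\qquad\|p_{\rho'}-p_\rho\|\lesssim o_\rho\quad\text{for }\rho/8\le\rho'\le\rho/2.\tag{4.5}$$

**Proposition 4.2.** *We have $[\![\mathcal O]\!]\lesssim[\![\mathcal T]\!]+\delta_1+1/N$.*

*Proof.* Let
$$\eta=\rho^{-1}\int_0^r\chi_\rho\,(\partial_r\zeta^\parallel-p_\rho^r)\,dr'.$$
By the definition of $p_\rho$, this vanishes both at $r=0$ and for $r\ge2\rho$. It obeys $|\eta|+\rho|\nabla\eta|\lesssim1$. Integrating by parts in $r'$ expresses $\eta$ through $H$ and undifferentiated values of $\zeta$. Lemma 3.1 then gives $\|\partial_t\eta\|^2\lesssim\mathcal D/\rho$.

We claim that
$$\rho\nabla\eta=\chi_\rho(\nabla\zeta-p_\rho+e),\qquad\|e\|_{L^2(r<2\rho)}\lesssim\rho^{1/2}\gamma_\rho .$$
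For the $r$ component this is (4.4). For the $s$ component we use two facts.

- Since $\partial_r\partial_s\zeta^\parallel=\partial_s\partial_r\zeta^\parallel$, (4.4) bounds $\partial_s\zeta-p^s_\rho$.
- Since $\chi_\rho$ is nonincreasing, integrating from $2\rho$ gives $\rho|\partial_s\eta|\le\chi_\rho\int_0^{2\rho}|\partial_s(\partial_r\zeta^\parallel-p_\rho^r)|\,dr'$.

In particular $\rho^{1/2}\|\nabla\eta\|\lesssim o_\rho$.

In (3.1) we replace $\tilde Q$ by $Q$ at a cost $O(\rho)$, and we subtract $Q(p_\rho)$. The subtracted term is
$$\int Q(p_\rho)\cdot\nabla\eta=-\int\eta\,\partial_s[Q^s(p_\rho)]=O(\gamma_\rho o_\rho).$$
Monotonicity therefore gives $\mathcal F(\eta)\ge c\beta_\rho^2-C\gamma_\rho^2-C\rho$. We compare this with the upper bound from Lemma 3.3, absorb $\beta_\rho$, and sum over the $O(N)$ values of $\rho$. ∎

We also record the force on a boundary layer. Suppose that $Z=Z(s,t)$ satisfies $|Z|+\rho|\partial_sZ|\lesssim1$, and that $\rho\leq8\delta$. In (3.1), replace $\nabla\zeta$ by $p_\rho$ and integrate the tangential term by parts. By (4.5),
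$$\mathcal F(\chi_\rho Z)=-\oint Z\big(Q^r(p_\rho)+\cos\theta_e\big)+O(o_{2\rho}+\rho+\mathcal D^{1/2}).\tag{4.6}$$

## 5. The adapted wedge flow

### 5.1. Stokes flow in a wedge

Fix a slope $p$, and write $\theta=\theta(p)$ and $m=m(p)$. Consider the wedge $\{r>0,\ y<0\}$, where $y=z-p\cdot x$. In the plane orthogonal to its edge, take polar coordinates $(\varrho,\vartheta)$, with $\vartheta$ measured from the wetted wall. Set
$$f(\vartheta)=C\big[\cos\theta\,(\sin\vartheta-\vartheta\cos\vartheta)-\vartheta\sin\theta\sin\vartheta\big],\qquad C=\frac{\sin\theta}{m(\theta-\sin\theta\cos\theta)},$$
$$\mathsf U=f'e_\varrho-fe_\vartheta,\qquad\mathsf P=-2C\varrho^{-1}\cos(\vartheta-\theta).$$
We have $f''+f=2C\sin(\vartheta-\theta)$, $f(0)=f'(0)=0$, and $f(\theta)=-\sin\theta/m$. It follows that $(\mathsf U,\mathsf P)$ solves the Stokes equations for all $0<\vartheta<\pi$.

Let $\mathsf S=\mathsf PI-\mathbb D\mathsf U$. On $y=0$ we have
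$$\mathsf U\cdot(-p,1)=1,\qquad\mathsf S(-p,1)=-\frac{R(p)}r(-p,1),\qquad R(p)=\frac{\sin\theta}{m\,G'(\theta)}.\tag{5.1}$$

Moreover, $\mathsf U=\operatorname{curl}\mathbf a$, where $\mathbf a(r,y;p)$ is the stream function $\varrho f$ times a unit vector along the edge. The potential $\mathbf a$ is homogeneous of degree one in $(r,y)$ and vanishes to second order on the wetted wall. In any region $y\le Cr$ we have $\varrho\sim r+|y|$ and
$$|\nabla^k\mathbf a|\lesssim r^{2-k}/\varrho\qquad(k\le2).$$
The derivatives of $\mathbf a$ with respect to $p$ obey the same bounds.

### 5.2. The test field

Let $\bar\zeta(r,s)$ be the average of $\zeta$ against a radial mollifier of radius $r/2$ centered at $(r,s)$. From now on $p=\nabla\bar\zeta$. Set
$$\mathfrak b=|\nabla\zeta-p|+r^{-1}|\zeta-\bar\zeta|+r|\nabla p|+r^2|\nabla^2p| .$$
On squares of side comparable to $r$, compare $\zeta$ with affine functions, using Poincaré's inequality and (4.5). This gives
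$$\mathfrak b\lesssim1,\qquad\int_{\varepsilon<r<2\delta}\mathfrak b^2\,\frac{dx}r\lesssim\mathcal O .\tag{5.2}$$
It also shows that, for $\varepsilon\le\rho\le\delta$, $p$ differs from $p_\rho$ by $O(\mathcal O^{1/2})$ in $L^2(dx/r)$ on the strip $\rho<r<2\rho$.

Let $V$ be the average of $|\partial_t\zeta|$ over the mollification disc. Consider an amplitude $\alpha(x,t)$, supported in $\varepsilon\le r\le2\delta$, such that
$$|\alpha|\lesssim a\lesssim1,\qquad r|\nabla\alpha|+r^2|\nabla^2\alpha|\lesssim a\mathfrak b+\mathfrak c,\qquad|\partial_t\alpha|+r|\nabla\partial_t\alpha|\lesssim N^{-1}+V/r .$$
Here $\mathfrak c(r)$ is bounded, and $\|\mathfrak c\|_*^2:=\int\mathfrak c^2\,dx/r\lesssim1$. With $y=z-\bar\zeta(x)$, we define
$$\Phi=\operatorname{curl}\big[\tilde\alpha\,\mathbf a(r,y;p)\big],\qquad\tilde\alpha=\alpha\,\chi\big(|y|/(C_1\delta)\big).$$

**Lemma 5.1.** *The field $\Phi$ is admissible. It satisfies $\|\Phi\|_{\mathsf B}^2\lesssim N$ and $\Phi\cdot\mathcal N=\alpha+O(\mathfrak b+\mathfrak c)$. Moreover, for every admissible $w$,*
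$$\mathsf B(\Phi,w)=\int\alpha R(p)\,w\cdot\mathcal N\,\frac{dx}r+O\big((1+\mathcal O^{1/2})\|w\|_{\mathsf B}\big),\tag{5.3}$$
$$\mathcal F(\Phi\cdot\mathcal N)=-\int\alpha\operatorname{div}Q(p)\,dx+O\big(a\mathcal O+\|\mathfrak c\|_*\mathcal O^{1/2}+\delta\big),\tag{5.4}$$
$$[\![\mathsf B(u,\Phi)+\mathcal F(\Phi\cdot\mathcal N)]\!]=O(1/N).\tag{5.5}$$

*Proof.* Let $\mathfrak r=a\mathfrak b+\mathfrak c+\mathbf 1_{|y|\ge C_1\delta}$, restricted to the support of $\tilde\alpha$. By (5.2), $\|\mathfrak r/\varrho\|^2_{L^2(\Omega)}\lesssim1+\mathcal O$.

Since $\nabla y=(-p,1)$, errors arise only when a derivative falls on $\tilde\alpha$ or on $p$. The bounds on $\mathbf a$ give
$$\Phi=\tilde\alpha\mathsf U+O(\mathfrak r),\qquad\nabla\Phi=\tilde\alpha\nabla\mathsf U+O(\mathfrak r/\varrho),\qquad\operatorname{div}(\tilde\alpha\mathsf S)=O\big(\mathfrak r/(r\varrho)\big).$$
Here $\nabla\mathsf U$ is computed with $p$ frozen. On $\Sigma$ we have $|y|\le r\mathfrak b$ and $\mathcal N=(-p,1)+O(\mathfrak b)$. The first assertions follow.

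*The viscous term.* The field $\Phi$ vanishes on $\Sigma_s$. Passing to flat derivatives costs $O(\|w\|_{\mathsf B})$, because $r|\nabla\Phi|+|\Phi|\lesssim1$. Since $\operatorname{div}w=0$, up to the error in (5.3) we have
$$\mathsf B(\Phi,w)=-\int_\Omega\tilde\alpha\mathsf S:\nabla w=-\int\alpha\,\mathsf S\mathcal N\cdot w\,dx+\int_\Omega\operatorname{div}(\tilde\alpha\mathsf S)\cdot w .$$
By (5.1), $\mathsf S\mathcal N=-R(p)\mathcal N/r+O(\mathfrak b/r)$ on $\Sigma$. The two weighted bounds on $w$ in Lemma 3.1 now give (5.3).

*The capillary term.* Up to a gravity term of size $O(\delta)$, $\mathcal F(\Phi\cdot\mathcal N)$ is the first variation of the area of $\Sigma$ under $\Phi$. Put $\Phi^\Sigma(x)=\Phi(x,\zeta(x))$. Then
$$\mathcal F(\Phi\cdot\mathcal N)=\int\mathsf T(\nabla\zeta):\nabla\Phi^\Sigma\,dx+O(\delta),$$
where $\mathsf T$ is the derivative of the area integrand for parametrized surfaces. For a gradient field $p$, the mean curvature formula reads
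$$\operatorname{div}\mathsf T(p)=\operatorname{div}Q(p)\,(-p,1).$$

The frozen field $\mathsf U$ is constant on $y=0$. Hence $\nabla\Phi^\Sigma=O((a\mathfrak b+\mathfrak c)/r)$. Replacing $\mathsf T(\nabla\zeta)$ by $\mathsf T(p)$ therefore costs
$$\int\mathfrak b\,(a\mathfrak b+\mathfrak c)\,\frac{dx}r\lesssim a\mathcal O+\|\mathfrak c\|_*\mathcal O^{1/2}.$$
Now integrate by parts. We have $(-p,1)\cdot\Phi^\Sigma=\alpha+O(a\mathfrak b+\mathfrak c)$ and $|\nabla p|\le\mathfrak b/r$, so the new error has the same size. This proves (5.4).

*Inertia.* We have $|\Phi|\lesssim1$, $|\nabla\Phi|\lesssim1/\varrho$, and $|\partial_t\Phi|\lesssim N^{-1}+V/\varrho$. By Lemma 3.1, $\|V/\varrho\|_{L^2(\Omega)}^2\lesssim\int V^2dx/r\lesssim\mathcal D$. The second term in (1.4) is thus $O(\mathcal D)$, and the first contributes $O(1)$ at the endpoints. This proves (5.5). ∎

## 6. The Cox–Voinov law

### 6.1. Proof of Theorem 2.1

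Normalize $\|\phi\|_{C^2}=1$ and put $\mathfrak e=\delta_1+N^{-1}\log(1/\delta)+[\![\omega]\!]$. The left side of the estimate is bounded, so we may assume that $\mathfrak e\le1$. Propositions 4.1 and 4.2 give $[\![\mathcal T+\mathcal O]\!]\lesssim\mathfrak e$.

Apply Lemma 5.1 with
$$\alpha=\phi\kappa/R(p),\qquad\kappa=\chi_\delta-\chi_\varepsilon .$$
We may take $\mathfrak c$ to be $r$ plus the indicator function of the support of $\kappa'$. We obtain
$$\Big[\!\!\Big[\int\phi\kappa j\,\partial_t\zeta\,\frac{dx}r\Big]\!\!\Big]=\Big[\!\!\Big[\int\phi\kappa\,\frac{\operatorname{div}Q(p)}{R(p)}\,dx\Big]\!\!\Big]+O(\mathfrak e^{1/2}).\tag{6.1}$$

*Step 1: The left side.* We have $\int\kappa\,dr/r=\log(\delta/\varepsilon)$ and $j\zeta=H+O(r)$. Integration by parts in time shows that the left side of (6.1) equals
$$\Big[\oint\phi H\Big]_{\tau=0}^{\tau=T}-\int_0^T\!\!\oint H\partial_\tau\phi\,d\tau+O(\mathfrak e).$$

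*Step 2: The right side.* Since $Q^r=-\cos\theta$, (5.1) gives $R^{-1}\partial_rQ^r=m\,\partial_rG(\theta)$. Also $\partial_rp^s=\partial_sp^r$. Hence, for a smooth vector function $\mathsf F$,
$$R(p)^{-1}\operatorname{div}Q(p)=\partial_r[\mathcal G(p)]+\mathsf F(p)\cdot\partial_sp .\tag{6.2}$$
By $\dot H^{1/2}$ duality in $s$, the contribution of the last term is bounded by a multiple of
$$\delta+\int_0^1\|D_hp\|^2_{L^2(\varepsilon<r<2\delta)}\,\frac{dh}{h^2}.$$
We split the range of $h$ into three parts.

- For $h>\delta_2$, the integral is $\lesssim\delta/\delta_2=\delta_1$.
- For $\varepsilon<h<\delta_2$, we have $\|D_hp\|\lesssim X_h$, so it is $\lesssim\mathcal T$.
- For $h<\varepsilon$, it is $\lesssim\varepsilon\|\partial_sp\|^2\lesssim\mathcal O$.

The first term of (6.2) contributes
$$-\int\phi\,\kappa'\,\mathcal G(p)\,dx=\oint\phi\big(\mathcal G(p_\delta)-\mathcal G(p_\varepsilon)\big)+O(\mathcal O^{1/2}).$$

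*Step 3: The microscopic angle.* Let $Z=Q^r(p_\varepsilon)+\cos\theta_e$, so that $|\mathcal G(p_\varepsilon)|\lesssim|Z|$. As in the proof of Proposition 4.2, $\|\partial_tp_\varepsilon\|\lesssim\mathcal D^{1/2}/\varepsilon$. Lemma 3.3 therefore applies to $\chi_\varepsilon Z$, and it gives $|[\![\mathcal F(\chi_\varepsilon Z)]\!]|\lesssim\mathfrak e^{1/2}$.

By (4.6), $[\![\,\|Z\|^2]\!]\lesssim\mathfrak e^{1/2}$. So the term $\mathcal G(p_\varepsilon)$ contributes $O(\mathfrak e^{1/4})$, and the theorem follows. ∎

### 6.2. The macroscopic surface

Let $\bar H$ be the average of $\zeta$ in $r$ against $(\chi_{\delta_0}-\chi_\varepsilon)\,dr/r$. Then $|\bar H-H|\lesssim1/N$. By Lemma 3.1, $\|\partial_t\bar H\|^2\lesssim\mathcal D/N$. Thus, for $t_1<t_2$,
$$\|H(t_2)-H(t_1)\|\lesssim\big((t_2-t_1)/N\big)^{1/2}+1/N .\tag{6.3}$$

**Proposition 6.1.** *Every family with fixed volume that obeys (2.1) has a subsequence converging to some $\zeta^0$. Its trace $H^0$ satisfies $\partial_\tau H^0\in L^2$. For every $\tau$, $\zeta^0(\tau)$ is the unique capillary surface with trace $H^0(\tau)$ and the given volume.*

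*Proof.* By (6.3) and the slope bound, along a subsequence $H^\varepsilon\to H^0$ uniformly and $\zeta^\varepsilon\rightharpoonup\zeta^0$ weakly in $L^2(0,T;H^1)$. The bound on $\partial_t\bar H$ gives $\partial_\tau H^0\in L^2$.

Let $\eta$ be Lipschitz on $D$, with zero trace and zero mean. Recall that the Bogovskii operator $\mathcal B$ is a right inverse of the divergence, bounded from mean-zero $L^q$ to $W_0^{1,q}$ for $1<q<\infty$ [5]. Let $\xi(z)$ vanish near $z=0$ and equal one for $z\ge1/M$. Use $\psi=(-\xi'\mathcal B\eta,\xi\eta)$ in (1.4), which is allowed by density. Since $\|u\|^2_{L^3(z>0)}\lesssim\mathcal D$, we get
$$\Big|\Big[\!\!\Big[\int_DQ(\nabla\zeta^\varepsilon)\cdot\nabla\eta+g\zeta^\varepsilon\eta\Big]\!\!\Big]\Big|\lesssim N^{-1/2}\Big(\sup_t\|\eta\|_{\rm Lip}+[\![\,\|\partial_t\eta\|^2]\!]^{1/2}\Big).\tag{6.4}$$

Let $\zeta^\sharp$ be a mollification of $\zeta^0$ in $\tau$, with trace $H^\sharp$. Let $\mathsf E$ be a mean-zero extension operator that is bounded from ${\rm Lip}$ to ${\rm Lip}$, from $L^2$ to $L^2$, and from $H^{1/2}$ to $H^1$. For example, cut off $J_rf$ and subtract a multiple of an interior bump. Take
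$$\eta=\zeta^\varepsilon-\zeta^\sharp-\mathsf E(H^\varepsilon-H^\sharp).$$
The right side of (6.4) then tends to zero. Letting $\varepsilon\to0$ and then removing the mollification, we find that
$$\int_0^T\!\!\int_DQ(\nabla\zeta^\varepsilon)\cdot\nabla(\zeta^\varepsilon-\zeta^0)+g\zeta^\varepsilon(\zeta^\varepsilon-\zeta^0)\longrightarrow0 .$$
Monotonicity gives strong convergence. Now (6.4) with fixed $\eta$ shows that $\zeta^0(\tau)$ is a capillary surface for almost every $\tau$.

Monotonicity also shows that two capillary surfaces of equal volume and slope at most $M$ satisfy $\|\zeta_1-\zeta_2\|_{H^1}\lesssim\|H_1-H_2\|_{H^{1/2}}$. This gives uniqueness, and it extends the conclusion to every $\tau$. ∎

### 6.3. Proof of Theorem 2.2

We use the boundary regularity theorem of Lieberman [17]. It states that a bounded weak solution of a uniformly elliptic quasilinear equation in divergence form, with Hölder coefficients, bounded right side, and $C^{1,\alpha}$ Dirichlet data, is bounded in $C^{1,\alpha'}(\bar D)$ for some $\alpha'>0$.

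The slope bound makes our equation uniformly elliptic. So any limit $\zeta^0$ from Proposition 6.1 is bounded in $C^{1,\alpha'}(\bar D)$ and continuous into $C^1(\bar D)$.

The hypothesis on the contact line gives $\omega\lesssim\delta_2^{\alpha}$. In Theorem 2.1 we let $\varepsilon\to0$ and then $\delta\to0$. This shows that $\zeta^0$ solves (1.2), with initial contact line $H_0$.

It remains to prove uniqueness, which also gives convergence of the whole family. Let $w=\zeta_1-\zeta_2$ be the difference of two solutions, and let $K=\max_{\partial D}|w|$. Then
$$Lw:=-\operatorname{div}(\mathsf A\nabla w)+gw=c,$$
where $c$ is constant in $x$ and $\mathsf A$ is Hölder continuous and uniformly elliptic.

Let $Z$ solve $LZ=1$ with zero boundary values. Then $\|Z\|_{C^1}\lesssim1\lesssim\int Z$. The maximum principle gives $|w-cZ|\le K$. Since $\int w=0$, it follows that $|c|\lesssim K$.

At a boundary point where $w=K$, the tangential slopes of $\zeta_1$ and $\zeta_2$ agree. Since $w\le K+|c|Z$, we also have $\partial_\nu w\ge-CK$ there. Hence $\theta(\nabla\zeta_1)\le\theta(\nabla\zeta_2)+CK$, and so $\partial_\tau w\le CK$ at that point. The case $w=-K$ is symmetric. Gronwall's inequality gives $K\equiv0$. ∎

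## 7. Slow contact lines

We now prove Theorem 2.3. Let $\zeta^0$ be a limit from Proposition 6.1. On $\partial D$, set
$$c_e=\cos\theta_e,\qquad\theta^*=\theta(\nabla\zeta^*),\qquad c^*=\cos\theta^*,\qquad v=\partial_\tau H^*,\qquad a=\sup|\theta^*-\theta_e| ,$$
where $H^*$ is the trace of $\zeta^*$. Then $|v|\lesssim a$. Let $c^0$ be the weak normal trace of $Q(\nabla\zeta^0)$. The relative energy
$$\mathcal R=\mathscr I(\zeta^0)-\mathscr I(\zeta^*)-\oint(c^*-c_e)(H^0-H^*)$$
is comparable to $\|\zeta^0-\zeta^*\|_{H^1}^2$. We must show that it vanishes.

Fix $\tau_1\le T$. In this section the brackets $[\![\cdot]\!]$ denote integration over $0\le\tau\le\tau_1$. We write $o(1)$ for terms that vanish as $\varepsilon\to0$ and then $\delta\to0$. Only these terms and constants denoted by $C_*$ may depend on $T$ or on higher norms of $\zeta^*$.

Let $K=\log(1/\delta)$, and define
$$\kappa=\frac1K\int_{\delta^2}^\delta\chi_\rho\,\frac{d\rho}\rho-\frac1K\int_\varepsilon^{\varepsilon/\delta}\chi_\rho\,\frac{d\rho}\rho .$$
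Let $\Phi$ be the field of Lemma 5.1 with $\alpha=v\kappa$. For this amplitude $\|\mathfrak c\|_*=o(1)$.

The Cox profile $p^a(r,s,\tau)$ has tangential component $\partial_sH^*$, and its angle $\theta^a$ is given by
$$G(\theta^a)=G(\theta_e)+\frac{\log(r/\varepsilon)}N\big(G(\theta^*)-G(\theta_e)\big).$$
By (5.1) and (1.2),
$$\frac{vR(p^a)}{Nr}=-\partial_r\cos\theta^a .\tag{7.1}$$
We measure the deviation from this profile by
$$\mathcal X=N[\![\,\|u-\Phi/N\|_{\mathsf B}^2]\!],\qquad\Pi=\frac1N\Big[\!\!\Big[\int\kappa|p-p^a|^2\frac{dx}r\Big]\!\!\Big],\qquad\Lambda=\mathcal X+a^2\Pi .$$
These quantities are bounded. So are $[\![\mathcal T]\!]$ and $[\![\mathcal O]\!]$, by Section 4. Passing to subsequences, we may assume that they all converge.

*Step 1: The force near the wall.* Let $\eta$ be supported in $r\le2\delta_1$. Split it by a dyadic partition of unity in $r$, with first piece $\chi_\varepsilon\eta$. Suppose that the pieces satisfy the hypotheses of Lemma 3.3, with amplitudes such that $\sum A_\rho\rho/\delta_1=o(1)$ and $\sum A_\rho\rho^{1/2}\lesssim1$. We claim that
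$$[\![\mathcal F(\eta)]\!]=\Big[\!\!\Big[\int\kappa\,\eta\,\partial_r\cos\theta^a\,dx\Big]\!\!\Big]+O(\Lambda^{1/2}\|\eta\|_\sharp)+o(1),\tag{7.2}$$
provided that the quantity
$$\|\eta\|_\sharp^2=\frac1N\Big[\!\!\Big[\int\Big(\frac{\eta^2}{r+\varepsilon}+(r+\varepsilon)|\nabla\eta|^2\Big)dx\Big]\!\!\Big]$$
is bounded.

To see this, let $\psi$ be the sum of the fields from Lemma 3.3. Then $[\![\mathcal F(\eta)+\mathsf B(u,\psi)]\!]=o(1)$. Summing the first estimate of that lemma with $w=\psi$ gives $[\![\,\|\psi\|_{\mathsf B}^2]\!]\lesssim N\|\eta\|_\sharp^2$. Now write $u=(u-\Phi/N)+\Phi/N$. The first part contributes $O(\mathcal X^{1/2}\|\eta\|_\sharp)$. For the second part, use (5.3), replace $R(p)$ by $R(p^a)$ at a cost $O(a\Pi^{1/2}\|\eta\|_\sharp)$, and apply (7.1).

*Step 2: Absence of wrinkles.* Let
$$\sigma(k)=\int_0^{\delta_2}\frac{|e^{ikh}-1|^2}{(h+\varepsilon)^2}\,dh,\qquad\varpi=\sum_k\sigma(k)|k||\hat H|^2 .$$
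The symbol $\sigma(k)$ is comparable to $\min(\delta_2k^2,|k|,1/\varepsilon)$. The trace inequality in $r$, applied to each mode, gives $\varpi\lesssim\mathcal T+\delta_1$. Set
$$\eta=\chi_{\delta_1}^2\int_0^{\delta_2}\frac{D_{-h}D_h\tilde H}{(h+\varepsilon)^2}\,dh .$$

Adding $h^{-1}\chi_{\delta_1}^2D_{-h}D_h\tilde H$ to the function $\eta_h$ of Proposition 4.1 removes $\tilde H$ from its definition. For this sum, (4.2) holds without the term $Y_h$, apart from the boundary term in (3.1). After integration against $h\,dh/(h+\varepsilon)^2$, that boundary term is $O(\mathcal D^{1/2}\varpi^{1/2})$. By (4.3), the total contribution of the functions $\eta_h$ is $o(1)$. Hence
$$c[\![\mathcal T]\!]\le[\![\mathcal F(\eta)]\!]+o(1).$$

The function $\eta$ is covered by Step 1. Its amplitudes are $A_\rho\lesssim1+\log(\delta_2/\rho)$ for $\rho\le\delta_2$, and $A_\rho\lesssim\delta_2/\rho$ otherwise. For each $r$, Plancherel's theorem gives $\|\partial_t\eta\|_{L^2(ds)}\lesssim\mathcal D^{1/2}/(r+\varepsilon)$. It also gives $\|\eta\|_\sharp^2\lesssim[\![\varpi]\!]$.

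The integral in (7.2) is $O(C_*\delta_2)$, as we see by moving both differences onto the smooth function $\partial_r\cos\theta^a$. With Proposition 4.2, we conclude that
$$[\![\mathcal T+\mathcal O+\varpi]\!]\lesssim\Lambda+o(1).\tag{7.3}$$

*Step 3: The macroscopic contact line.* For smooth $Z(s,\tau)$, the equation for $\zeta^0$ gives
$$[\![\mathcal F(\chi_\rho Z)]\!]=\Big[\!\!\Big[\oint Z(c^0-c_e)\Big]\!\!\Big]+o(1),\qquad\delta^2\le\rho\le\delta.\tag{7.4}$$
Comparing this with (7.2) yields $[\![\,\|c^0-c^*\|^2]\!]\lesssim\Lambda+o(1)$.

Let $w=\zeta^0-\zeta^*$, and let $\chi_0$ be a fixed collar cutoff. Test the difference of the two capillary equations with $D_{-h}(\chi_0^2D_hw)$, and integrate against $dh/h^2$. Their constant right sides differ by $O(\|w\|_{H^1})$. Arguing as for (4.2), we obtain
$$\int_0^1\|\chi_0\nabla D_hw\|^2\frac{dh}{h^2}\lesssim\|c^0-c^*\|\,\|\partial_sw\|_{L^2(\partial D)}+C_*\mathcal R .$$
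By the trace inequality, the left side controls $\|\partial_sw\|^2_{L^2(\partial D)}$ up to $C\mathcal R$. Therefore
$$[\![\,\|\partial_s(H^0-H^*)\|^2]\!]\lesssim\Lambda+C_*[\![\mathcal R]\!]+o(1).\tag{7.5}$$

*Step 4: The profile.* For dyadic $\rho\in[\varepsilon,\delta]$, take $Z_\rho=Q^r(p_\rho)+\cos\theta^a(\rho)$. Comparing (4.6) and (7.2) for $\eta=\chi_\rho Z_\rho$ gives, uniformly in $\rho$,
$$[\![\,\|Z_\rho\|^2]\!]\lesssim\Lambda+[\![o_{2\rho}]\!]+o(1).$$
For the tangential component, (4.4) gives $\|p_\rho^s-\partial_sJ_\rho H\|\lesssim\gamma_\rho$. Plancherel's theorem gives $\|\partial_s(J_\rho-J_{\delta_2})H\|^2\lesssim\varpi$. Also $\partial_sJ_{\delta_2}H\to\partial_sJ_{\delta_2}H^0$ as $\varepsilon\to0$.

On bounded sets, $p$ is a Lipschitz function of $(Q^r(p),p^s)$. We average over the dyadic scales, whose number is comparable to $N$. The terms $o_\rho$ then disappear, because they are square summable. By (7.3) and (7.5), $\Pi\lesssim\mathcal X+a^2\Pi+C_*[\![\mathcal R]\!]+o(1)$. For small $a_0$ we conclude that
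$$\Pi+[\![\mathcal O]\!]\lesssim\mathcal X+C_*[\![\mathcal R]\!]+o(1).\tag{7.6}$$

*Step 5: Relative energy.* We expand
$$\mathcal X=N[\![\mathsf B(u,u)]\!]-[\![\mathsf B(u,\Phi)]\!]-[\![\mathsf B(\Phi,u-\Phi/N)]\!]$$
and treat the three terms in turn.

A capillary surface minimizes $\mathscr I$ among graphs with the same trace and volume. So (1.3) gives
$$N[\![\mathsf B(u,u)]\!]\le\mathscr I(\zeta^*(0))-\mathscr I(\zeta^0(\tau_1))+o(1).$$

For the second term, integrate by parts in (5.4) and replace $p$ by $\nabla\zeta$. Together with (5.5), this gives
$$-[\![\mathsf B(u,\Phi)]\!]=[\![\mathcal F(v\kappa)]\!]+O(a[\![\mathcal O]\!])+o(1).$$
The inner average in the definition of $\kappa$ contributes $o(1)$, by (7.2). The outer average is given by (7.4). Hence
$$-[\![\mathsf B(u,\Phi)]\!]=\Big[\!\!\Big[\oint v(c^0-c_e)\Big]\!\!\Big]+O(a[\![\mathcal O]\!])+o(1).$$

For the third term, use (5.3) and replace $R(p)$ by $R(p^a)$. By Lemma 3.1 this costs $O(a(\Pi\mathcal X)^{1/2})$. Then (7.1) and an integration by parts in time, as in Section 6.1, give
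$$[\![\mathsf B(\Phi,u-\Phi/N)]\!]=\Big[\!\!\Big[\oint(c_e-c^*)(\partial_\tau H^0-v)\Big]\!\!\Big]+O\big(a(\Pi\mathcal X)^{1/2}\big)+o(1).$$

Finally, $\frac d{d\tau}\mathscr I(\zeta^*)=\oint(c^*-c_e)v$. Adding these relations gives
$$\mathcal R(\tau_1)+\mathcal X\le\Big[\!\!\Big[\oint v(c^0-c^*)-\partial_\tau c^*\,(H^0-H^*)\Big]\!\!\Big]+Ca\big(\mathcal X+\Pi+[\![\mathcal O]\!]\big)+o(1).$$

Test the equations for $\zeta^0$ and $\zeta^*$ with $\partial_\tau\zeta^*$, and test the differentiated equation for $\zeta^*$ with $w$. Both test functions have zero mean. The boundary integral above then equals
$$\int_D\big(Q(\nabla\zeta^0)-Q(\nabla\zeta^*)-DQ(\nabla\zeta^*)\nabla w\big)\cdot\nabla\partial_\tau\zeta^*\le C_*\mathcal R .$$

Insert (7.6), choose $a_0$ small enough to absorb $\mathcal X$, and pass to the limit. We arrive at
$$\mathcal R(\tau_1)\le C_*\int_0^{\tau_1}\mathcal R\,d\tau .$$
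Gronwall's inequality gives $\zeta^0=\zeta^*$. Every subsequential limit is therefore $\zeta^*$, and the whole family converges. ∎
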